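\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pa}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Fast diffusion of Jupiter-crossing asteroids along mean motion
resonances, for every eccentricity of Jupiter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the restricted planar elliptic three-body problem
Sun--Jupiter--asteroid. Fix \emph{any} eccentricity $e_0\in(0,1)$ of Jupiter
and \emph{any} mean motion resonance at which the ellipse of the asteroid can
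cross that of Jupiter. For every small enough mass ratio $\mu$ we construct
orbits whose semi major axis stays within $\OO(\sqrt{\mu|\ln\mu|})$ of its
resonant value for all positive time, while the osculating ellipse visits
prescribed Jupiter-crossing ellipses in any order. In particular the
eccentricity drifts across the whole crossing range, up to values arbitrarily
close to $1$. Each transition takes a time $\OO(\mu^{-1}|\ln\mu|^K)$, and the
power of $\mu$ is optimal for orbits of this kind.

The proof uses no numerical computation and no genericity assumption. The drift
is produced by weak encounters with Jupiter, and the non-degeneracy that it
requires is deduced from the collision singularities of the averaged potential.
Ellipses which do not cross that of Jupiter are not covered.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Instabilities at mean motion resonances}

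The Kirkwood gaps of the asteroid belt lie where the period of an asteroid is
commensurable with that of Jupiter. Since the work of Wisdom \cite{Wis} they
have been attributed to large changes of the eccentricity at nearly constant
semi major axis. The simplest model for this phenomenon is the restricted planar
elliptic three-body problem. It has two parameters, the mass ratio $\mu$ and the
eccentricity $e_0$ of the primaries.

F\'ejoz, Gu\`ardia, Kaloshin and Rold\'an \cite{FGKR} obtained such changes by
Arnol'd's mechanism of transition chains \cite{Arn}. For $\mu=10^{-3}$ and small
enough $e_0>0$ they found an orbit in the $1:7$ resonance whose eccentricity
goes from below $0.48$ to above $0.67$, while its semi major axis stays within
$0.027$ of $7^{2/3}$. They have a similar result for the $3:1$ resonance. Their
theorems assume three non-degeneracy conditions, which are checked numerically
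for each resonance. The threshold for $e_0$ is not quantified, and the time of
diffusion is left as a conjecture. Gu\`ardia, Kaloshin, Mart\'in and Rold\'an
\cite{GKMR1,GKMR2} have since obtained stochastic behavior and time estimates in
the $3:1$ resonance, again as $e_0\to0$ and under numerically checked
hypotheses.

In other parts of the phase space, diffusion is known for small $e_0$ near a
Lagrange point \cite{CG} and near parabolic motions \cite{DKRS,GPS}. Hu and Wu
\cite{HW} construct horseshoes near parabolic motions for all $e_0\in(0,1)$, and
report growth of the angular momentum there in a companion paper. These results
do not concern drift along a mean motion resonance.

Our purpose is to prove drift along a resonance with no smallness of $e_0$, with
no unverified hypothesis, and with an essentially sharp bound on the time.

\subsection{Main results}

Identify the plane with $\mathbb C$ and put the Sun at the origin. Jupiter has
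position $q_0(t)$. It moves counterclockwise on an ellipse of semi major axis
$1$ and eccentricity $e_0$, with period $2\pi$, and at $t=0$ it is at its
perihelion, on the positive real axis. The position $x$ of the asteroid obeys
\begin{equation}\label{eq:motion}
\ddot x=-\frac{x}{|x|^3}+\mu\nabla W(x,t),\qquad
W=\frac1{|x-q_0|}-\frac1{|x|}-\frac{x\cdot q_0}{|q_0|^3}.
\end{equation}
All the orbits that we consider turn counterclockwise. Let $a$, $e$ and $\hat g$
be the osculating semi major axis, eccentricity and argument of the perihelion,
and let $z=e\exp(i\hat g)$ be the eccentricity vector. Along our orbits these
heliocentric quantities $a,z$ differ by $\OO(\mu)$ from the barycentric ones
used in \cite{FGKR}.

For coprime $k,m\ge1$, the resonance $k:m$ is located at $a_*=(m/k)^{2/3}$. We
will see that an ellipse with $a=a_*$ crosses that of Jupiter transversally
exactly when $z$ belongs to
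\[
\CC=\{z:\ |z|<1,\ |a_*z-e_0|>|a_*-1|\}.
\]
This set is an open disc minus a closed disc, so it is connected. It is nonempty
if and only if $a_*>(1-e_0)/2$, which we assume throughout. The infimum of the
eccentricity on $\CC$ is
\[
e_c=\max\Bigl(0,\frac{|a_*-1|-e_0}{a_*}\Bigr).
\]

\noindent\textbf{Main Result.} {\em Let $0<e_0<1$, let $k:m$ be any resonance
with $a_*>(1-e_0)/2$, and let $e_c<e_-<e_+<1$. There are $\mu_0,C,K>0$ such that
for every $0<\mu<\mu_0$ equation \eqref{eq:motion} has a solution with
\[
e(0)<e_-\quad\text{and}\quad e(T)>e_+\qquad\text{for some }\
0<T\le C\mu^{-1}|\ln\mu|^K,
\]
while $|a(t)-a_*|\le C\sqrt{\mu|\ln\mu|}$ for all $t\ge0$.}

\medskip
In fact the eccentricity and the perihelion can be prescribed independently, and
infinitely many times.

\begin{theorem}\label{th:main}
Let $0<e_0<1$ and let $k:m$ be a resonance with $a_*>(1-e_0)/2$. Given a finite
subset of $\CC$ and $\delta>0$, there are $\mu_0,C,K>0$ and a compact set
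$\mathcal K\subset\CC$ with the following property. For every $0<\mu<\mu_0$ and
every sequence $(z_n)_{n\ge0}$ in the finite set, there are a solution of
\eqref{eq:motion} on $[0,\infty)$ and times $0=t_0<t_1<\cdots\to\infty$ such
that
\[
|z(t_n)-z_n|<\delta,\qquad t_{n+1}-t_n\le C\mu^{-1}|\ln\mu|^K,
\]
and, for all $t\ge0$,
\[
z(t)\in\mathcal K,\qquad |a(t)-a_*|\le C\sqrt{\mu|\ln\mu|},\qquad
|x(t)-q_0(t)|\ge C^{-1}\sqrt\mu\,|\ln\mu|^{1/10}.
\]
\end{theorem}

The Main Result follows, because $-e\in\CC$ whenever $e_c<e<1$.

\subsection{Refinements and comments}

\subsubsection{The range of eccentricities}

If $|a_*-1|\le e_0$ then $e_c=0$, and the drift covers any compact interval of
$(0,1)$. For the actual value $e_0=0.048$ the thresholds are as follows.
\begin{center}
\begin{tabular}{c|cccccc}
resonance&$3:2$&$2:1$&$7:3$&$5:2$&$3:1$&$1:7$\\\hline
$e_c$&$0.247$&$0.511$&$0.675$&$0.754$&$0.980$&$0.714$
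\end{tabular}
\end{center}

\subsubsection{Speed of diffusion}

Theorem~\ref{th:lower} in the appendix shows that an orbit with the last three
properties of Theorem~\ref{th:main} needs a time at least $c/(\mu|\ln\mu|)$ to
join two different level curves of an explicit function $D$ on $\CC$. So our
bound is sharp up to logarithms. At fixed $e_0$ it is much shorter than the time
$|\ln(\mu e_0)|/(\mu^{3/2}e_0)$ conjectured in \cite{FGKR}. That conjecture
refers to different orbits, and we do not settle it.

\subsubsection{What is not proved}

The constants depend on $e_0$ and $\mu_0$ is not explicit, so we claim nothing
at $\mu=10^{-3}$. More importantly, one would like to have $e_c=0$ for every
resonance, and we do not achieve this. For small $e_0$ the intervals of
\cite{FGKR} lie below $e_c$, so Theorem~\ref{th:main} does not contain the
theorems of that paper. For non-crossing ellipses the system is analytic with a
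single fast angle. By Neishtadt's averaging theorem \cite{Nei}, the resonant
energy $h$ of \eqref{eq:h} is then almost constant for times longer than any
power of $1/\mu$. Our mechanism consists in changing $h$, so it cannot work
there at polynomial speed.

\subsection{Mechanism of instability}

A crossing ellipse meets the ellipse of Jupiter at two nodes. Each node singles
out values of the resonant phase which lead to a collision. We call them
\emph{walls}. Along our orbits the phase advances by small steps and jumps over
the walls. By adjusting how close to a wall it lands, we choose the kick that
the semi major axis receives. Opposite kicks at the two nodes restore $a$, and
move $z$ in either direction along a level curve of $D$. A slower secular drift
moves $z$ across these curves.

Orbits with repeated encounters go back to Poincar\'e's solutions of the second
species. They are constructed in \cite{BM,FNS,GLS} for the circular problem. The
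work closest to our mechanism is that of Bolotin \cite{Bol}, on chaotic almost
collision orbits of the elliptic problem with small $\mu$ and small $e_0$. There
the encounters deflect the asteroid by angles of order one, whereas ours tend to
zero with $\mu$. The use of one encounter to aim at a later one is familiar from
the theory of resonant returns \cite{VMGC}. Averaged resonant dynamics with
crossing singularities is studied in \cite{MG}. The idea of steering slow
variables by switching between averaged systems comes from \cite{GT,BG}.

\subsection{Sketch of the proof}

There are four steps.
\begin{enumerate}
\item We define $D$ and show that each of its level curves is regular and
symmetric, and that the relative speeds at the nodes vary along it
(Section~\ref{sec:kepler}).
\item We estimate the return map. The averaged potential has logarithmic
singularities at the walls, with coefficients given by the relative speeds.
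Hence one of its moments varies along any given level curve of $D$. This takes
the place of the numerical hypotheses of \cite{FGKR}
(Section~\ref{sec:elliptic}).
\item We show that suitable curves of initial conditions contain subarcs which
receive a prescribed kick at the next wall, and are then stretched into curves
of the same kind (Section~\ref{sec:walls}).
\item The moments are the coefficients of the drift of $D$ in powers of $1/h$.
We choose the kicks so as to cross every level curve
(Section~\ref{sec:diffusion}).
\end{enumerate}

\noindent\emph{Notation.} From now on $e_0,k,m$ are fixed. Constants $c,C>0$ and
the symbols $\OO$, $o$, $\asymp$ are uniform for $z$ in compact subsets of
$\CC$. We write $v\times v'=\Im(\bar vv')$.

\section{The Keplerian problem}\label{sec:kepler}

\subsection{The nodes and the delay}

In polar coordinates $x=re^{i\theta}$, a Kepler motion with $a=a_*$ satisfies
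\[
\frac1r=w(\theta)=\frac{1+\Re(\bar ze^{i\theta})}{G^2},\qquad
\dot x=\frac{i(e^{i\theta}+z)}{G},\qquad G=\sqrt{a_*(1-|z|^2)} .
\]
Let $w_0$ and $G_0=\sqrt{1-e_0^2}$ be the same objects for Jupiter. Put
$Be^{i\theta_0}=e_0/G_0^2-z/G^2$ with $B\ge0$. Expanding the squares gives
\begin{equation}\label{eq:cross}
B^2-(G^{-2}-G_0^{-2})^2=\frac{|a_*z-e_0|^2-(a_*-1)^2}{a_*G^2G_0^2}.
\end{equation}
So $z\in\CC$ if and only if $B>0$ and $G^{-2}-G_0^{-2}=B\cos\gamma$ for some
$\gamma\in(0,\pi)$. In that case
\[
w-w_0=B\bigl(\cos\gamma-\cos(\theta-\theta_0)\bigr),
\]
and the ellipses cross transversally at the two \emph{nodes}
$\theta_1=\theta_0-\gamma$ and $\theta_2=\theta_0+\gamma$. At node $j$ let $r_j$
be the radius and let $u_j=\dot x-\dot q_0$ be the difference of the two orbital
velocities. The numbers $u_j\times\dot x=\dot x\times\dot q_0$ are nonzero, and
have opposite signs for $j=1,2$.

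The \emph{delay} is the difference between the times that the two bodies take to
go from node $1$ to node $2$:
\[
D(z)=\int_{\theta_1}^{\theta_2}\Bigl(\frac1{Gw^2}-\frac1{G_0w_0^2}\Bigr)d\theta .
\]
It is analytic on $\CC$. The symmetry $x(t)\mapsto\overline{x(-t)}$ preserves
\eqref{eq:motion}, sends $z$ to $\bar z$ and exchanges the nodes. Hence
$D(\bar z)=D(z)$.

We record two formulas. First, displace a Kepler motion by $\delta x(t)$. The
times $t,t^0$ at which the asteroid and Jupiter pass through node $j$ change
according to $\delta x+\dot x\,\delta t=\dot q_0\,\delta t^0$. Therefore
\begin{equation}\label{eq:offset}
\delta(t-t^0)=-\frac{u_j\times\delta x}{u_j\times\dot x}.
\end{equation}
Second, $u_j=i(\lambda e^{i\theta_j}+\Omega)$, where $\lambda=1/G-1/G_0$ and
$\Omega=z/G-e_0/G_0$. The angular component of $u_j$ equals $(G-G_0)/r_j$. This
gives
\begin{equation}\label{eq:u}
\lambda+\Re(\Omega e^{-i\theta_j})=-\frac{\lambda GG_0}{r_j},\qquad
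|u_j|^2=|\Omega|^2-\lambda^2-\frac{2\lambda^2GG_0}{r_j}.
\end{equation}

\subsection{The level curves of the delay}

\begin{lemma}\label{lem:levels}
\textup{(a)} If $z\in\CC$ is not real, then $r_1\ne r_2$ and
$\pa_{\hat g}D\ne0$.

\textup{(b)} If $z\in\CC$ is real, the derivative of $D$ along the real axis is
not zero.

\textup{(c)} Every connected component of a level set of $D$ meets the real
axis.
\end{lemma}

\begin{proof}
(a) With $\phi=\theta-\theta_0$, write
\[
w=G^{-2}+A\cos\phi+\sigma\sin\phi,\qquad
w_0=G_0^{-2}+A_0\cos\phi+\sigma\sin\phi .
\]
Here $A_0-A=B$, and $\sigma=-e_0G_0^{-2}\sin\theta_0$ is nonzero because $z$ is
not real. At the nodes $w=w_*\mp\sigma\sin\gamma$, with
$w_*=G^{-2}+A\cos\gamma>0$. So $r_1\neq r_2$.

Under a rotation of the ellipse, $\pa_{\hat g}w=-w'$ and
$\pa_{\hat g}\theta_j=w'/(w'-w_0')$. At the nodes $w'-w_0'=\mp B\sin\gamma$.
Thus
\[
\pa_{\hat g}D=\frac1{B\sin\gamma}\sum_{j=1,2}r_j^2
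\Bigl(\frac{w_0'}{G}-\frac{w'}{G_0}\Bigr)(\theta_j).
\]
Put $\Sigma=1/G+1/G_0$. Then $\Sigma\lambda=B\cos\gamma$ and
$\Sigma(A_0/G-A/G_0)=B(w_*+1/(GG_0))$. Substitution yields
\[
\pa_{\hat g}D=\frac{2\sigma r_1^2r_2^2}{\Sigma\sin\gamma}
\Bigl[(w_*^2+\sigma^2\sin^2\gamma)\cos^2\gamma
+2w_*\Bigl(w_*+\frac1{GG_0}\Bigr)\sin^2\gamma\Bigr]\ne0 .
\]

(b) The Hamiltonian flow of $\Im z=-G\,\Re\dot x-\sin\theta$ preserves $a$ and
keeps $z$ real. It displaces the position by $\delta x=-G-ix\,\Re\dot x$. Now
$\Omega$ is real, and \eqref{eq:u} gives
$\lambda=-\Omega\cos\theta_j/(1+GG_0/r_j)$. In particular $\Omega\ne0$, since
$u_j\ne0$. We find
\[
u_j\times\delta x=G(\lambda\cos\theta_j+\Omega)
+\frac{\Omega r_j\sin^2\theta_j}{G}
=\Omega\Bigl[G-\frac{G\cos^2\theta_j}{1+GG_0/r_j}
+\frac{r_j\sin^2\theta_j}{G}\Bigr].
\]
The bracket is positive. So the two variations \eqref{eq:offset} have opposite
signs, and their difference $\delta D$ is not zero.

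(c) We use uniqueness in Lambert's problem \cite{Sim}, \cite[Section 7]{AU}: two
points which are not on the same ray from the Sun are joined, in a given
positive time, by exactly one counterclockwise Keplerian arc of less than one
turn. Applied to the arcs from node $1$ to node $2$, and then to the
complementary arcs, it shows that $D$ never takes the values $0$ and
$2\pi(a_*^{3/2}-1)$.

Let a sequence in $\CC$ converge to a boundary point with $|z|<1$. By
\eqref{eq:cross}, $B\sin\gamma\to0$. Along a subsequence $B\to0$, $\gamma\to0$
or $\gamma\to\pi$, and so $D$ tends to one of these two values. Hence no level
set accumulates on such a boundary point.

By (a) and (b) the level sets are regular curves, and off the real axis $|z|$ is
strictly monotone along them. Follow one in the direction of decreasing $|z|$.
If it never met the axis, it would stay in a compact subset of $\CC$. It would
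then be a closed curve, which contradicts monotonicity.
\end{proof}

\subsection{The relative speeds}

Put $\Lambda=2\pi/k$.

\begin{lemma}\label{lem:speeds}
Consider an arc of a level curve of $D$ which is symmetric with respect to the
real axis. The function $\max(|u_1|^{-1},|u_2|^{-1})$ is not constant on it. If
$D\in\Lambda\ZZ$ on the arc, then $|u_1|^{-1}+|u_2|^{-1}$ is not constant on it
either.
\end{lemma}

\begin{proof}
If the maximum is constant, one of the $|u_j|$ is constant on a subarc, and so
on the whole arc by analyticity. By symmetry the other one equals the same
constant. Since $r_1\ne r_2$ off the axis, \eqref{eq:u} forces $G=G_0$ along the
arc. This contradicts Lemma~\ref{lem:levels}(a).

If $a_*=1$ then $0<|D|<2\pi=\Lambda$, and the second assertion is void. Let
$a_*\ne1$, and suppose that $f=|u_1|^{-1}+|u_2|^{-1}$ is constant on the arc.

\emph{The arc is algebraic.} The function $f$ is analytic and algebraic on
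$\CC$, so it suffices to see that it is not constant on $\CC$. Launch the
asteroid with $a=a_*$ from a point of the ellipse of Jupiter at radius
$r<2a_*$, at a small angle with the velocity of Jupiter. As the angle tends to
zero, both nodes tend to that point, and $f$ tends to
$2/|\sqrt{2/r-1/a_*}-\sqrt{2/r-1}|$. This depends on $r$, which ranges over an
interval because $e_0>0$.

Pass to a subarc which avoids $z=0$. Let $\eta_j,\eta_j^0$ be the eccentric
anomalies of the nodes on the two ellipses, and put
\[
Y=a_*^{3/2}(\eta_2-\eta_1)-(\eta_2^0-\eta_1^0).
\]
By Kepler's equation $D-Y$ is algebraic, so $Y$ is algebraic along the arc. So
is $\exp(ikY)$, because $ka_*^{3/2}=m$. The exponential of a nonconstant
algebraic function is transcendental. Hence $Y$ is constant on the arc.

\emph{$D$ and $Y$ cannot both be constant.} We use Lagrange's variables for
Lambert's theorem. Let $2\rho_\pm$ be $r_1+r_2$ plus or minus the distance
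between the nodes. Define $\chi\in(0,\pi)$ and $\alpha_\pm$ by
$\cos\chi=|z|\cos\frac{\eta_1+\eta_2}2$ and
$\alpha_\pm=\chi\pm\frac{\eta_2-\eta_1}2$. Then
$\rho_\pm=a_*(1-\cos\alpha_\pm)$, and the time of flight is
$a_*^{3/2}[\alpha-\sin\alpha]_{\alpha_-}^{\alpha_+}$. Put
$V_\pm=a_*^{-1/2}\cot(\alpha_\pm/2)$, so that $V_\pm^2=2/\rho_\pm-1/a_*$. Define
$\alpha^0_\pm$ and $V_\pm^0$ in the same way for Jupiter. At a generic point of
the arc,
\[
dD=\sum_\pm\pm\Bigl(\frac1{V_\pm}-\frac1{V^0_\pm}\Bigr)d\rho_\pm,\qquad
dY=\sum_\pm\pm\Bigl(\frac{a_*}{V_\pm}-\frac1{V^0_\pm}\Bigr)
\frac{d\rho_\pm}{\rho_\pm},
\]
where a term is omitted if its $\rho_\pm$ is constant.

Since $e_0>0$, the pair $(\rho_+,\rho_-)$ determines the nodes on the ellipse of
Jupiter, and hence $z$, up to finitely many choices. So $\rho_+$ and $\rho_-$
are not both constant. Since $dD=0$ and
$\epsilon:=(V_\pm^0)^2-V_\pm^2=1/a_*-1\ne0$, neither of them is constant.
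Dividing the relations $dY=0$ and $dD=0$, we see that
$(a_*V^0-V)/(\rho(V^0-V))$ takes the same value for both signs. With
$P=(V^0-V)^2$ and $\omega=1+1/a_*$ one computes
\[
\frac8\rho=2\omega+P+\frac{\epsilon^2}P,\qquad
\frac{a_*V^0-V}{\rho(V^0-V)}
=\frac{a_*}{16}\Bigl(2\omega^2-\epsilon^2+\omega P
-\frac{\omega\epsilon^2}{P}-\frac{\epsilon^4}{P^2}\Bigr).
\]
The last expression is strictly increasing in $P>0$. So $P_+=P_-$ and
$\rho_+=\rho_-$. This is impossible, because the nodes are distinct.
\end{proof}

\section{The elliptic problem}\label{sec:elliptic}

\subsection{The return map}

Let $T_*=2\pi m$. For $z\in\CC$ and small $y$, write $\xi=(\tau,y,z)$ and let
$x(t;\xi)$ be the Kepler motion with eccentricity vector $z$ which makes $k$
turns in time $T_*+y$ and crosses the ray $\theta=\theta_0(z)$ at time $\tau$.
Thus $y$ is a function of $a$, comparable to $a-a_*$, and $\tau$ is the resonant
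phase.

We describe solutions of \eqref{eq:motion} by their osculating parameters
$\xi(t)$. Let $\varkappa=3a_*T_*$ be the derivative of $y$ with respect to the
Kepler energy at $y=0$. For a function $F(\xi)$, let $X_F$ be its Hamiltonian
vector field divided by $\varkappa$. Then
\begin{equation}\label{eq:var}
\frac{dF}{dt}=\mu\varkappa\,\nabla W\cdot X_Fx(t;\xi),\qquad
X_y=-(1+\OO(y))\,\pa_\tau .
\end{equation}
If $F$ depends only on $(y,z)$, then $X_F$ is tangent to the levels of $y$ and
invariant under translations of $\tau$.

Start at time $\tau$ with osculating parameters $\xi$. After $k$ turns the
solution is again on the ray $\theta=\theta_0(z)$, at a time $\tau'+T_*$ and
with new values $y',z'$. We set $\Pi(\xi)=(\tau',y',z')$. Since
\eqref{eq:motion} is $2\pi$-periodic, the iterates of $\Pi$ describe true
solutions.

For $y=0$ the Kepler motion collides with Jupiter at node $j$ exactly when
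$\tau\in\tau_j(z)+\Lambda\ZZ$, where the $\tau_j$ are locally analytic and
$\tau_1-\tau_2=D$. These values of $\tau$ are the \emph{walls of type $j$}. They
cut the $\tau$-line into \emph{cells}, whose lengths are alternately $d$ and
$\Lambda-d$, where
\[
d=\operatorname{dist}(D(z),\Lambda\ZZ).
\]

For general $\xi$, consider the $k$ passages of $x(t;\xi)$ through its $j$-th
node during $[\tau,\tau+T_*+y]$, and the passages of Jupiter through the same
point. The \emph{offset} $\beta_j(\xi)$ is the difference $t-t^0$ of least
modulus between such passage times. Near a wall of type $j$ it is smooth, with
$\pa_\tau\beta_j=1$ and $\beta_j=\tau-\tau_j(z)+\OO(y)$ modulo $\Lambda$. Put
\[
b_j=\min(|\beta_j|,\tfrac12),\qquad b=\min(b_1,b_2),\qquad
c_j(z)=2\varkappa/|u_j|.
\]
The averaged potential
\[
U(\tau,z)=\varkappa\int_0^{T_*}W\bigl(x(t;\tau,0,z),t\bigr)\,dt
\]
is $\Lambda$-periodic in $\tau$ and satisfies $U(-\tau,\bar z)=U(\tau,z)$.

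\begin{proposition}\label{prop:map}
On $\{y=0\}$,
\begin{equation}\label{eq:U}
U=-c_1\ln b_1-c_2\ln b_2+\OO(1),\qquad \nabla^nU=\OO(b^{-n})\quad(n=1,2).
\end{equation}
Suppose that $|y|$ and $\mu/b^2$ are small enough. Then $\Pi(\xi)$ is defined.
During the $k$ turns the osculating parameters change by $\OO(\mu/b)$ and the
distance to Jupiter is at least $cb$. Moreover, for any fixed smooth function
$F(y,z)$:
\begin{itemize}
\item[\textup{(a)}] $\Pi(\xi)=(\tau+y,y,z)+R(\xi)$, with $R=\OO(\mu/b)$ and
$\nabla R=\OO(\mu/b^2)$.
\item[\textup{(b)}] With $\varrho=|y|+b|\ln b|+\mu/b^2$, the $y$-component of
$R$ satisfies
\[
R_y=\sum_j\frac{\mu c_j}{\beta_j}+\OO\Bigl(\frac{\varrho\mu}{b}\Bigr),\qquad
\pa_\tau R_y=-\sum_j\frac{\mu c_j}{\beta_j^2}
+\OO\Bigl(\frac{\varrho\mu}{b^2}\Bigr).
\]
\item[\textup{(c)}] If $|y|/b$ is small enough,
$F\circ\Pi-F=\mu X_FU(\tau,z)+\OO(\mu|y|/b^2+\mu^2/b^3)$.
\item[\textup{(d)}] If $X_F\beta_1=0$ on $\{y=0\}$, then
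\[
F\circ\Pi-F=\mu\,\OO\bigl(|\ln b|+|y|/b+1/b_2\bigr).
\]
The same holds with the nodes exchanged. If $X_F\beta_1=X_F\beta_2=0$ on
$\{y=0\}$, the last term is absent.
\end{itemize}
\end{proposition}

\begin{proof}
The Kepler motion keeps away from Jupiter, except in fixed small neighborhoods
of at most two times $t^0_j$, at which Jupiter passes through a node. There,
with $\rho=|t-t^0_j|+b_j$,
\begin{equation}\label{eq:lin}
x(t;\xi)-q_0(t)=(t-t^0_j)u-\beta_jv+\OO(\rho^2).
\end{equation}
Here $u=u_j+\OO(y)$, and $v$ is the velocity of the asteroid at the node. These
vectors are independent, so $|x-q_0|\asymp\rho$. The $n$-th derivatives of $W$
are therefore $\OO(\rho^{-1-n})$, and their integrals are $\OO(b^{-n})$ for
$n\ge1$.

Replacing \eqref{eq:lin} by its linear part changes
$\int\pa_\tau^n|x-q_0|^{-1}dt$ by $\OO(1)$, $\OO(|\ln b|)$ and $\OO(1/b)$ for
$n=0,1,2$. For the linear part, the integral with $n=0$ is
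$-2|u|^{-1}\ln|\beta_j|$ plus a smooth function. This proves \eqref{eq:U}.

Write \eqref{eq:var} as $\dot\xi=\mu f(t,\xi)$. The bounds
$\nabla^nf=\OO(\rho^{-2-n})$ hold as long as $\xi(t)$ is within $cb$ of its
initial value $\xi$. Since $\mu/b\ll b$, a continuity argument gives
$\xi(t)-\xi=\OO(\mu/b)$. By Gronwall's inequality, $\xi(t)-\xi$ differs from
$\mu\int f(t,\xi)\,dt$ by $\OO(\mu^2/b^3)$, and the derivatives of these two
quantities differ by $\OO(\mu^2/b^4)$. The section is far from Jupiter, so the
dependence of the endpoints on $\xi$ contributes $\OO(\mu)$ to the derivatives,
and the shift of the final time contributes $\OO(\mu|y|+\mu^2/b)$ to the values.
At the final time $\tau'=\tau(t)+y(t)$. This proves (a).

Together with \eqref{eq:var} and the integrals computed above, it also proves
(b). At $y=0$ the integrand in \eqref{eq:var} is $T_*$-periodic for $F=F(y,z)$,
and its integral is $\mu X_FU$. Restoring $y$ costs $\OO(\mu|y|/b^2)$. This
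proves (c).

Suppose that $X_F\beta_j=0$ on $\{y=0\}$. By \eqref{eq:offset}, for the
colliding motion $(\tau_j(z),0,z)$ we have $X_Fx=\alpha u_j$ at the time of
collision, with $\alpha=\alpha(z)$ real. So, along the true solution and near
$t_j^0$,
\[
X_Fx=\alpha(\dot x-\dot q_0)+\OO(\rho+|y|),
\]
with $\alpha$ evaluated at the initial $z$. It follows that
\begin{equation}\label{eq:cancel}
\nabla\frac1{|x-q_0|}\cdot X_Fx
=\alpha\frac d{dt}\frac1{|x-q_0|}+\OO\Bigl(\frac{\rho+|y|}{\rho^2}\Bigr).
\end{equation}
Thus this encounter changes $F$ by $\mu\,\OO(|\ln b_j|+|y|/b_j)$. Without the
hypothesis it changes $F$ by $\OO(\mu/b_j)$. This proves (d).
\end{proof}

\subsection{Adapted coordinates}\label{sec:box}

Let $Z$ be the $z$-component of $X_D$ on $\{y=0\}$. The Poisson bracket of
$\Re z$ and $\Im z$ is $\pm G/a_*\ne0$. So, by Lemma~\ref{lem:levels}, $Z$ is a
nowhere vanishing field tangent to the level curves of $D$. It is reversed by
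$z\mapsto\bar z$.

Fix a point of $\CC$ and let $D_0$ be the value of $D$ there. Let $s$ be the
time along the flow of $Z$, counted from the real axis. By
Lemma~\ref{lem:levels}, the point lies in the interior of a \emph{box}
\[
Q=\{|s|\le s_0,\ |D-D_0|\le d_0\},
\]
with $(s,D)$ defined on a slightly larger box. In these coordinates $Z=\pa_s$,
and conjugation is $s\mapsto-s$. If the level curves are closed, the box may
overlap itself in $\CC$. We then work with lifts to the $(s,D)$-plane.

On $\{y=0\}$ we have $\beta_2-\beta_1=D$ modulo $\Lambda$, and $X_y\beta_j=-1$.
The functions $X_D\beta_1$ and $X_s\beta_1$, taken at $y=0$, depend only on $z$.
Define
\[
\DD=D+y\,X_D\beta_1,\qquad S=s+y\,X_s\beta_1 .
\]
Since $X_DD=0$ and $X_sD=-1$, on $\{y=0\}$ we get
\begin{equation}\label{eq:adapted}
X_\DD\beta_1=X_\DD\beta_2=0,\qquad X_S\beta_1=0,\qquad X_{S-y}\beta_2=0 .
\end{equation}
By Proposition~\ref{prop:map}(d), encounters hardly change $\DD$. Those at node
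$1$ hardly change $S$, and those at node $2$ change $S$ and $y$ by almost the
same amount.

We call one of the two kinds of cell \emph{marked} and the other one
\emph{main}. If $D_0\notin\Lambda\ZZ$, we take $d_0$ so small that $d$ is
bounded below near $Q$, and mark the cells which begin with a wall of type $2$.
If $D_0\in\Lambda\ZZ$, we take $d_0<\Lambda/4$ and mark the cells of length
$|D-D_0|$.

\subsection{Non-degeneracy of the averaged potential}

Let $\psi=X_\DD U$. For $l\ge0$ put
\[
\varphi_l(z)=\int_0^\Lambda\psi\,U^l\,d\tau,\qquad
\varphi_l^*(z)=\pm\int_{\text{marked cell}}\psi\,U^l\,d\tau,
\]
with the sign $+$ if the marked cell begins with a wall of type $2$, and the
sign $-$ otherwise.

\begin{lemma}\label{lem:moments}
We have $\psi=\OO(|\ln b|)$ and $\nabla\psi=\OO(1/b)$. The functions $\varphi_l$
and $\varphi_l^*$ are odd in $s$, and have modulus of continuity
$C_l\,\rho|\ln\rho|^{l+1}$ at small distances $\rho$. There is $K\ge0$ such that
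$\varphi_K$ does not vanish identically on $\{|s|\le s_0,\ D=D_0\}$.
\end{lemma}

\begin{proof}
In the integral which defines $\psi$, subtract near each encounter the exact
derivative of \eqref{eq:cancel}. What remains is the product of
$\nabla|x-q_0|^{-1}$ with a smooth function which is $\OO(|t-t_j^0|+b_j)$. This
gives the bounds on $\psi$.

To compare the integrals at two points at distance $\rho$, remove the
$C\rho$-neighborhoods of the walls. They contribute
$\OO(\rho|\ln\rho|^{l+1})$. Elsewhere, integrate the bound
$\nabla(\psi U^l)=\OO(|\ln b|^l/b)$. This argument also applies across a level
$D\in\Lambda\ZZ$, where the marked cell has length zero.

By \eqref{eq:adapted}, the flow of $X_\DD$ on $\{y=0\}$ covers that of $Z$, acts
on the $\tau$-lines by translations, and preserves the walls. Hence
\[
\pa_sM_{l+1}=(l+1)\varphi_l,\qquad\text{where}\quad
M_l=\int_0^\Lambda U^l\,d\tau,
\]
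and likewise for the integrals over a cell. The symmetry
$(\tau,z)\mapsto(-\tau,\bar z)$ preserves $U$. It reverses the order of the
walls and exchanges their types, so it preserves each kind of cell. Thus these
moments are even in $s$, and $\varphi_l,\varphi^*_l$ are odd.

Finally, $\int_0^1|\ln\tau|^ld\tau=l!$. By \eqref{eq:U} and Minkowski's
inequality, as $l\to\infty$ through even values,
\[
\Bigl(\frac{M_l}{l!}\Bigr)^{1/l}\longrightarrow
\begin{cases}\max(c_1,c_2)&\text{if }D\notin\Lambda\ZZ,\\
c_1+c_2&\text{if }D\in\Lambda\ZZ.\end{cases}
\]
If every $\varphi_l$ vanished on the arc, this limit would be constant on it.
Lemma~\ref{lem:speeds} excludes that.
\end{proof}

We fix such a $K$. We then decrease $d_0$ so that
$\max_{|s|\le s_0}|\varphi_K(s,D)|\ge c$ for $|D-D_0|\le2d_0$.

\section{Transitions across the walls}\label{sec:walls}

\subsection{Scales and entry curves}

In this section $z$ stays in a fixed compact subset of $\CC$. Put
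\[
H=M|\ln\mu|,\qquad \eps=\sqrt{\mu H},\qquad \kappa=H^{1/3}.
\]
The constant $M$ will be large, and the constants $c,C,C_j$ of this section do
not depend on it. Once $M$ is fixed, $o(\cdot)$ refers to $\mu\to0$.

Call $\xi$ \emph{admissible} if $\eps\le y\le3\eps$ and $b\ge\eps H^{-2/5}$.
Then $\mu/b^2\le H^{-1/5}$, so Proposition~\ref{prop:map} applies and
$R=o(\eps)$. At each step $\tau$ advances by $y+o(\eps)$ and the walls move by
$o(\eps)$. Along an admissible orbit, a cell and an adjacent wall are therefore
passed in $\OO(1/\eps)$ steps, over which
\begin{equation}\label{eq:sums}
\sum\frac\eps b=\OO(H),\qquad\sum|\ln b|=\OO(1/\eps).
\end{equation}
In particular $z$ changes by $\OO(\eps)$ during such a passage.

Call $\xi$ \emph{far} if $\tau$ is at distance at least $C_1\eps$ from the walls
of $z$. We take $C_1$ so large that, for far points with $\eps\le y\le3\eps$,
this distance is comparable to $b$ during one step, and
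Proposition~\ref{prop:map}(c) applies. At far points define the \emph{energy}
\begin{equation}\label{eq:h}
h=\frac{y^2}{2\mu}+U(\tau,z).
\end{equation}
For large $M$ we have $|U|\le H/10$ at these points. So $y>0$ and
$0.9H\le h\le2.1H$ imply $1.2\eps\le y\le2.1\eps$.

At a far admissible point, Proposition~\ref{prop:map}(c) gives
$R_y=-\mu\pa_\tau U+\OO(\mu\eps/b^2)$. By \eqref{eq:U},
$U\circ\Pi-U=y\pa_\tau U+\OO(\eps^2/b^2)$. The main terms cancel, and
\begin{equation}\label{eq:dh}
h\circ\Pi-h=\OO(\eps^2/b^2).
\end{equation}
Thus $h$ changes by $\OO(1)$ along the far part of a cell, and by
$\OO(\eps\mu^{-1/4})$ along the part where $b\ge\mu^{1/4}$. By induction, an
orbit which enters the far part with $y>0$ and $0.95H\le h\le2.05H$ remains
admissible throughout it.

\begin{definition}
An \emph{entry curve} is a $C^1$ graph $\tau\mapsto(y,z)$ over a closed interval
of length $10\eps$, with the following properties. It lies in a cell of length
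$\ell\ge\frac12\eps H^{3/4}$, at distance between $C_1\eps$ and $(C_1+15)\eps$
from the next wall. On it $y>0$, $0.95H\le h\le2.05H$, and
\begin{equation}\label{eq:slope}
|dy/d\tau|+|dz/d\tau|\le C_2(1/H+\eps/\ell).
\end{equation}
An entry curve $\Gamma'$ is a \emph{successor} of $\Gamma$ if
$\Gamma'=\Pi^n(\Gamma_0)$ for a compact subarc $\Gamma_0\subset\Gamma$ and some
$n\ge1$, all the intermediate iterates being admissible.
\end{definition}

The constant $C_2$ is fixed in the next proof. Along an entry curve $z$ varies
by $o(\eps)$ and $h$ by $\OO(H^{1/4})=o(\kappa)$, so we may speak of its
position $z$ and its energy $h$.

Look at the cell after the next wall, for the value of $z$ at the midpoint of
the curve. If its length exceeds $\eps H^{3/4}$, the next wall is a \emph{simple
barrier}. Otherwise the next two walls form a \emph{double barrier}. In the
second case $\ell\asymp1$, and $h$ varies by $\OO(1)$ along the curve.

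\subsection{Prescribing the kicks}

\begin{proposition}\label{prop:kick}
Let $M$ be large and $\mu$ small. Let $\Gamma$ be an entry curve with energy
$h\in[0.99H,2.01H]$.
\begin{itemize}
\item[\textup{(a)}] Suppose the next barrier is simple, and let
$\kappa/2\le|\Delta|\le2\kappa$. Then $\Gamma$ has a successor in the cell after
the barrier, with energy $h+\Delta+o(\kappa)$.
\item[\textup{(b)}] Suppose the next barrier is double. Then $\Gamma$ has a
successor in the cell after the barrier, for which the change of energy has a
prescribed sign and modulus $\asymp H^{1/10}$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $\kappa'=\kappa$ in case (a) and $\kappa'=H^{1/10}$ in case (b). Let $y_0$
be a value of $y$ on $\Gamma$. We first follow the orbits until they are at
distance $C_1\eps$ beyond the barrier. This takes $n_1=\OO(1)$ steps in case (a)
and $n_1=\OO(H^{3/4})$ steps in case (b).

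\emph{Step 1: choice of a subarc.} In case (a) let the wall have type $j$. As
long as the iterates are admissible,
$\beta_j\circ\Pi^n=\beta_j+ny_0+o(\eps)$, and the derivative of this function
along $\Gamma$ is $1+o(1)$. Since $\Gamma$ has length $10\eps$, for some $n_0$
it contains a subarc on which $\beta_j+n_0y_0$ runs over $[-\eps/4,\eps/4]$. On
this subarc the iterates before $n_0$ have $b\ge\eps/2$, and
$\beta_j\circ\Pi^{n_0}$ covers $[-\eps/5,\eps/5]$. Let
$\beta_*=c_jy_0/\Delta$, and keep the part where
\[
1\le\beta_j\circ\Pi^{n_0}/\beta_*\le1+H^{-1/20}.
\]
Its length is $\asymp\eps\kappa^{-1}H^{-1/20}$. The $n_0$-th iterate is
admissible, and the later ones again have $b\ge\eps/2$.

In case (b) consider the nominal offsets $\beta_j+ny_0$, for $j=1,2$ and
$n\in\ZZ$. They form a $y_0$-periodic set, which has a gap of length at least
$y_0/2$. As the point runs along $\Gamma$, this set is translated by more than
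three periods, rigidly up to $\OO(\eps/H)$. Place $0$ in the gap, near one of
its ends. We obtain a subarc of length $\asymp\eps/\kappa'$ on which the nominal
offset closest to $0$ has the prescribed sign and modulus in
$[\eps/\kappa',2\eps/\kappa']$, while those of the opposite sign have modulus at
least $0.4\eps$.

As long as the true offsets are within $\eps/(10\kappa')$ of the nominal ones,
the iterates are admissible and $\sum\mu/b=\OO(\eps\kappa'/H)$. After at most
$n_1$ steps, the true offsets then differ from the nominal ones by
$\OO(\eps\kappa'H^{-1/4})=o(\eps/\kappa')$. By induction this holds throughout
the barrier.

\emph{Step 2: the energy.} In both cases at most two offsets have modulus less
than $\eps/3$. They have the prescribed sign, and the smallest one has modulus
$\asymp\eps/\kappa'$. The other offsets contribute $\OO(\ln H)$ to
$\sum\eps/|\beta_j|$. Between the two ends of the passage each $\ln b_j$, and
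hence $U$, changes by $\OO(\ln H)$. Here $\varrho=o(1)$, so
Proposition~\ref{prop:map}(b) shows that $h$ changes by
\[
(1+o(1))\sum_{|\beta_j|<\eps/3}\frac{c_jy_0}{\beta_j}+\OO(\ln H).
\]
This is the change claimed. By \eqref{eq:dh}, the next cell adds only $\OO(1)$.

\emph{Step 3: tangent vectors in the barrier.} Let
$(\delta\tau_n,\delta y_n,\delta z_n)$ be the iterates of a vector tangent to
the subarc, with $\delta\tau_0=1$. Put $\omega_n=|\delta y_n|+|\delta z_n|$, and
let $q_n$ be the value of $\mu/b^2$ at the $n$-th iterate. By
Proposition~\ref{prop:map}(a),
\begin{equation}\label{eq:tangent}
(\delta\tau,\delta y,\delta z)_{n+1}
=(\delta\tau_n+\delta y_n,\delta y_n,\delta z_n)
+\OO\bigl(q_n(|\delta\tau_n|+\omega_n)\bigr).
\end{equation}
In the barrier $\sum q_n\asymp\kappa'^2/H$. In both cases
$n_1\kappa'^2/H\to0$, and $\omega_0=o(\kappa'^2/H)$ by \eqref{eq:slope}. Hence
$\delta\tau_n=1+o(1)$ and $\omega_n=\OO(\kappa'^2/H)$. By
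Proposition~\ref{prop:map}(b), $-\pa_\tau R_y\asymp q_n$ at each step. So at the
exit, after normalization,
\[
\delta\tau=1,\qquad\delta y=-p,\qquad\omega=\OO(p),\qquad
\text{with}\quad p\asymp\kappa'^2/H .
\]
For small $\mu$ these constants do not depend on $C_2$.

\emph{Step 4: stretching in the next cell.} Count iterates from the exit. Let
$N$ be the first index at which some point of the arc is within $(C_1+4)\eps$ of
the next wall. Up to that index all points are far. If $\ell'$ is the length of
the new cell, then $N\asymp\ell'/\eps$, and at all points of the arc
\[
q_n\le\frac{C}{H\,(1+\min(n,N-n))^2}.
\]
We have $N\ge cH^{3/4}$ in case (a) and $N\asymp1/\eps$ in case (b). Thus
$pN\to\infty$, $pH\to\infty$ and $\ln N\le H/M$.

Suppose that $|\delta\tau_j|+\omega_j\le3(1+pj)$ for $j<n$. By
\eqref{eq:tangent}, $(\delta y_n,\delta z_n)$ differs from its initial value by
at most
\[
E_n=C\sum_{j<n}q_j(1+pj)\le\frac CH\Bigl(1+p\ln N+\frac{pn}{N-n+1}\Bigr).
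\]
Consequently, if $M$ is large,
\[
|\delta\tau_n-(1-pn)|\le\sum_{j\le n}E_j
\le C\,pn\Bigl(\frac1{pH}+\frac1M\Bigr)\le\frac{pn}2 .
\]
Also $\omega_n\le Cp+E_n\le1+pn/2$, which closes the induction. At $n=N$ we get
$\delta\tau_N\le-pN/3$ and $\omega_N\le Cp(1+N/H)$.

So the image of the subarc is a graph over $\tau$ with slope at most
$C(1/N+1/H)$. This fixes $C_2$. Its length is at least $c\eps H^{1/30}$ in case
(a) and $cH^{-9/10}$ in case (b), which is much more than $10\eps$. The piece of
length $10\eps$ nearest to the next wall is the required entry curve.
\end{proof}

\section{Existence of diffusing orbits}\label{sec:diffusion}

\subsection{The drift over a cycle}

We work near a box $Q$ of Section~\ref{sec:box}, and follow orbits through
successive entry curves. A \emph{cycle} is the passage from the end of one main
cell to the end of the next. Put
\[
\zeta=\exp(-H^{1/4}).
\]
This number is smaller than any power of $1/H$ and larger than any positive
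power of $\mu$. Proposition~\ref{prop:kick} allows three operations, for any
$h\in[H,2H]$.

\begin{itemize}
\item \emph{A run of type $(h,\pm)$}, available where $d\ge\zeta$. The energy is
$h+o(\kappa)$ in the main cells. It changes by $\pm\kappa+o(\kappa)$ at the
walls of type $2$, and by $\mp\kappa+o(\kappa)$ at those of type $1$. At each
wall we aim at the nominal energy of the next cell, so that errors do not
accumulate.
\item \emph{A reset}, available where $d\ge\zeta$. It brings the energy to the
value needed to start any given run. It takes $\OO(H)$ cycles and moves $z$ by
$\OO(\eps H)$.
\item \emph{Coasting at energy $h$}, available for all $d$. At each barrier we
take a change of energy directed towards $h$, of modulus about $\kappa$ if the
barrier is simple. The energy remains $h+\OO(\kappa)$.
\end{itemize}

Write $(1-t)^{-1/2}=\sum a_lt^l$, where $a_l>0$. Define
$\lambda_h=\kappa\sqrt{\mu/(2h)}$ and
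\begin{align*}
P_\pm(h,z)&=\sum_{l=0}^Ka_l\Bigl(\frac{\varphi_l(z)}{\kappa h^l}
\mp\bigl(l+\tfrac12\bigr)\frac{\varphi^*_l(z)}{h^{l+1}}\Bigr),\\
\NN(z)&=\sum_{l=0}^K\Bigl(\frac{|\varphi_l(z)|}{\kappa H^l}
+\frac{|\varphi^*_l(z)|}{H^{l+1}}\Bigr).
\end{align*}

\begin{lemma}\label{lem:cycle}
\textup{(a)} Over one cycle of a run of type $(h,\pm)$, starting at $z$, the
function $\DD$ changes by
\[
\lambda_h\bigl(P_\pm(h,z)+o(\NN(z))+\OO(\kappa^{-1}H^{-K-1})\bigr).
\]
The same holds, with either sign, for a cycle of coasting at energy $h$ with
$d\le3\zeta$.

\textup{(b)} Over $J$ cycles of a run of type $(h,\pm)$, the coordinate $s$
changes by $\pm J\lambda_h(1+o(1))+\OO(\eps)$.
\end{lemma}

\begin{proof}
(a) There are $\OO(\mu^{1/4}/\eps)$ iterates with $b<\mu^{1/4}$. By
\eqref{eq:adapted} and Proposition~\ref{prop:map}(d), each of them changes $\DD$
by $\OO(\mu H)$.

Consider the other iterates in one cell, and let $\tilde h$ be the energy at one
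of them. Their $z$-components are $z+\OO(\eps)$. By \eqref{eq:U} and
\eqref{eq:dh},
\[
\tau_{n+1}-\tau_n=\sqrt{2\mu(\tilde h-U(\tau_n,z))}\,
\bigl(1+\OO(\eps\mu^{-1/4})\bigr).
\]
By Proposition~\ref{prop:map}(c) and Lemma~\ref{lem:moments}, the increment of
$\DD$ is $\mu\psi(\tau_n,z)+\OO(\mu\eps/b^2)$. These increments form a Riemann
sum for
\[
\sqrt{\frac\mu2}\int\frac{\psi(\tau,z)\,d\tau}{\sqrt{\tilde h-U(\tau,z)}},
\]
taken over the part of the cell at distance at least $\mu^{1/4}$ from the walls.
All the errors so far add up to $\OO(\mu^{3/4}H)$.

Since $|U|\le\tilde h/9$ on this part, we may expand in $U/\tilde h$ up to order
$K$. We then extend the integrals of $\psi U^l$ to the whole cell. Let $h'$ and
$h''$ be the energies in the main and the marked cell. The change of $\DD$ over
the cycle is
\[
\sqrt{\frac\mu2}\sum_{l=0}^Ka_l\Bigl(\frac{\varphi_l}{h'^{\,l+1/2}}
+\Bigl(\frac1{h''^{\,l+1/2}}-\frac1{h'^{\,l+1/2}}\Bigr)
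\int_{\text{marked cell}}\psi U^l\,d\tau\Bigr)+\OO(\sqrt\mu\,H^{-K-3/2}).
\]
If the marked cell contains no iterate with $b\ge\mu^{1/4}$, we take $h''=h'$.

In a run of type $(h,\pm)$, the difference $h''-h'$ is $\pm\kappa(1+o(1))$ if
the marked cell begins with a wall of type $2$, and has the opposite sign
otherwise. With the sign convention for $\varphi_l^*$, this gives the formula.
If $d\le3\zeta$, the integrals over the marked cell are smaller than any power
of $1/H$, and $h'=h(1+o(1))$ is all that is needed.

(b) Split the orbit at the midpoints of the cells. On a piece around a wall of
type $1$ we have $b_2\ge c\zeta$, so $\sum1/b_2=\OO(H^{1/4}/\eps)$. By
\eqref{eq:adapted}, \eqref{eq:sums} and Proposition~\ref{prop:map}(d), $S$
changes by $\OO(\mu H^{1/4}/\eps)=o(\lambda_h)$.

On a piece around a wall of type $2$ the same holds for $S-y$. At the midpoints
$U=\OO(H^{1/4})=o(\kappa)$. So, by \eqref{eq:h}, $y$ changes by
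$\pm\lambda_h(1+o(1))$ on this piece. The incomplete pieces at the two ends, and
the difference $S-s$, contribute $\OO(\eps)$.
\end{proof}

\begin{lemma}\label{lem:norm}
We have $|P_\pm(h,z)|\le C\NN(z)$ for $h\in[H,2H]$, and
\[
\max_{h_+,h_-\in[H,2H]}|P_+(h_+,z)+P_-(h_-,z)|\ge c\,\NN(z).
\]
\end{lemma}

\begin{proof}
In the variable $t=H/h\in[\frac12,1]$ we have $P_\pm=\mathsf A(t)\pm\mathsf B(t)$,
where $\mathsf A,\mathsf B$ are polynomials of degree at most $K+1$ and
$\mathsf B(0)=0$. The number $\NN$ is comparable to the sum of the moduli of
their coefficients. This gives the first bound.

If the maximum vanishes, then $\mathsf A+\mathsf B$ and $\mathsf A-\mathsf B$
are opposite constants. So $\mathsf A=0$ and $\mathsf B=\mathsf B(0)=0$. The
maximum is therefore a norm on the finite dimensional space of such pairs, and
all norms on it are equivalent.
\end{proof}

\subsection{Crossing the level curves}

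\begin{proposition}\label{prop:box}
Let $z',z''$ be interior points of $Q$ at which $D\notin\Lambda\ZZ$. Every entry
curve in a small fixed neighborhood of $z'$, with energy in
$[H-3\kappa,2H+3\kappa]$, has a successor within $o(1)$ of $z''$, with energy in
the same interval. It is reached in $\OO(H^K/\mu)$ iterates, during which $z$
stays within $o(1)$ of $Q$.
\end{proposition}

\begin{proof}
Suppose that $D$ has to increase; the other case is the same with the signs
reversed. Put $\nu(D)=\max_{|s|\le s_0}\NN(s,D)$. By the choice of $K$,
\begin{equation}\label{eq:nu}
c\,\kappa^{-1}H^{-K}\le\nu(D)\le C\kappa^{-1}.
\end{equation}
We proceed by stages. Consider a stage which begins at a level $D_1$, and write
$\nu=\nu(D_1)$. By Lemma~\ref{lem:moments}, a displacement of $z$ by $\OO(\nu)$
changes $\NN$ and $P_\pm$ by
\[
\OO\bigl(\kappa^{-1}\nu|\ln\nu|^{K+1}\bigr)=o(\nu).
\]
The stage will take place in a strip $|D-D_1|=\OO(\nu)$,
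$|s|\le s_0+\OO(\nu)$. There $\NN\le2\nu$, and the error terms in
Lemma~\ref{lem:cycle}(a) are $o(\nu)\lambda_h$. Note also that $\DD-D=\OO(\eps)$,
that $\eps H=o(\zeta)$, and that $\zeta=o(\nu^2)$.

By Lemma~\ref{lem:cycle}, there is a constant $C_3$ such that a reset, followed
by a run which moves $s$ by at most $3s_0$, changes $D$ by at most $C_3\nu$.
Call a level $D$ \emph{safe} if its distance to $\Lambda\ZZ$ is at least
$2C_3\nu(D)$. From a safe level such a run stays in $\{d\ge\zeta\}$, so it can
be carried out. The initial level is safe, by \eqref{eq:nu}.

Assume that $D_1$ is safe. Among $D_1+3C_3\nu$ and $D_1+9C_3\nu$, choose a level
$D_2$ at distance at least $3C_3\nu$ from $\Lambda\ZZ$. All levels within
$o(\nu)$ of $D_2$ are safe. We now reach one of them.

\emph{Travel.} By Lemma~\ref{lem:norm}, and because $P_\pm$ are odd in $s$,
there are $|s_*|\le s_0$ and $h_\pm\in[H,2H]$ such that the values $p_\pm$ of
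$P_\pm(h_\pm,\cdot)$ at $(s_*,D_1)$ satisfy
\[
p_++p_-\ge c\nu .
\]
One of the two is at least $c\nu/2$. Say it is $p_+$; otherwise exchange the two
types of run below. We first use one run to bring $s$ to $s_*+\OO(\eps)$. After
it we still have $D<D_2$.

\emph{Round trips.} Perform a run of type $(h_+,+)$ until $s$ has increased by
$\nu$, and then a run of type $(h_-,-)$ until $s$ is back at its starting value.
Precede each run by a reset. By Lemma~\ref{lem:cycle}, this round trip raises
$D$ by
\[
\nu(p_++p_-)+o(\nu^2)\ge c\nu^2/2 .
\]
During the trip $D$ never drops below its starting value by more than
$\OO(\eps H)$, because both $p_+$ and $p_++p_-$ are at least $c\nu/2$. Repeat
the round trip until $D$ reaches $D_2$. This takes $\OO(1/\nu)$ trips, all
within $\OO(\nu)$ of $(s_*,D_1)$.

\emph{Coinciding walls.} The round trips have to be interrupted if
$D_0\in\Lambda\ZZ$ and $D_1<D_0<D_2$. In that case, as soon as
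$D\ge D_0-2\zeta$, we reset the energy to $h_+$ and coast until
$D\ge D_0+2\zeta$. By Lemma~\ref{lem:cycle}(a), each cycle raises $\DD$ by at
least $c\nu\lambda_{h_+}/4$. Each cycle moves $s$ by $\OO(\eps)$. So the total
displacement of $s$ is
\[
\OO\Bigl(\frac{\zeta\eps}{\nu\lambda_{h_+}}\Bigr)
=\OO\Bigl(\frac{\zeta H}{\nu\kappa}\Bigr)=o(\nu),
\]
and the estimate of the drift remains valid until the end. We then resume the
round trips from the current point. They do not return to $\{d<\zeta\}$.

\emph{Counting.} During a stage the runs move $s$ through a total length
$\OO(1)$. They take $\OO(1/\lambda_H)$ cycles, that is $\OO(1/(\kappa\mu))$
iterates. The resets and the coasting take fewer. By \eqref{eq:nu}, after
$\OO(\kappa H^K)$ stages $D$ has passed $D(z'')$, and it has done so by
$\OO(1/\kappa)$ at most. A last run brings $s$ to $s(z'')+\OO(\eps)$ and changes
$D$ by $\OO(1/\kappa)$.
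\end{proof}

\subsection{From entry curves to true orbits}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Since $D$ has no critical points, the set $\{D\in\Lambda\ZZ\}$ is nowhere dense.
Move the given points off it, by less than $\delta/2$. The set $\CC$ is
connected and is covered by the interiors of boxes. So any two of our points are
joined by a finite chain of points outside $\{D\in\Lambda\ZZ\}$, in which
consecutive points are interior to a common box. Only finitely many boxes occur.
Let $\mathcal K\subset\CC$ be a compact neighborhood of their union, and let $K$
be the largest of their exponents. Choose $M$ for $\mathcal K$, and then
$\mu_0$.

The first entry curve is a segment with $z=z_0$ and $y=\sqrt3\,\eps$, placed
before a wall and contained in $\{-4\pi\le\tau\le0\}$. Apply
Proposition~\ref{prop:box} repeatedly along the chains. We obtain entry curves
$\Gamma_0,\Gamma_1,\dots$ such that $\Gamma_n$ lies within $o(1)$ of $z_n$, and
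$\Gamma_{n+1}$ is a successor of $\Gamma_n$ reached in $\OO(H^K/\mu)$ iterates.
Their preimages form a decreasing sequence of nonempty compact subarcs of
$\Gamma_0$. Take a point in the intersection.

All its iterates are admissible, and each of them lasts a time $T_*+o(1)$. By
Proposition~\ref{prop:map}, between two returns the osculating parameters change
by $o(\eps)$, and the distance to Jupiter is at least
$c\eps H^{-2/5}=c\sqrt\mu\,H^{1/10}$. In particular $|a(t)-a_*|\le C\eps$ for
all $t\ge0$. This solution has all the stated properties.
\end{proof}

\appendix
\section{A lower bound for the time of diffusion}

\begin{theorem}\label{th:lower}
Let $\mathcal K\subset\CC$ be compact and let $C_0>0$. There is $C>0$ such that
the following holds for small $\mu$. If a solution satisfies
\[
z(t)\in\mathcal K,\qquad|a(t)-a_*|\le C_0\sqrt{\mu|\ln\mu|},\qquad
|x(t)-q_0(t)|\ge C\sqrt\mu
\]
on $[0,T]$, then
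\[
|D(z(T))-D(z(0))|\le C\bigl(\mu|\ln\mu|\,T+\sqrt{\mu|\ln\mu|}\bigr).
\]
\end{theorem}

\begin{proof}
Consider a subinterval of length at most $2T_*$, and the osculating Kepler
motion at its left end. Let $C$ be large. As long as the parameters have changed
by at most $\sqrt\mu$, this Kepler motion is at distance at least $C\sqrt\mu/2$
from Jupiter, and that distance is comparable to the true one. By \eqref{eq:lin}
the change of the parameters is then $\OO(\sqrt\mu/C)$, which is less than
$\sqrt\mu/2$. So these bounds hold on the whole subinterval.

Hence $b\ge cC\sqrt\mu$ for each complete return in $[0,T]$, and
Proposition~\ref{prop:map} applies. The function $\DD$ is defined over all of
$\CC$. By \eqref{eq:adapted} and Proposition~\ref{prop:map}(d), each return
changes it by $\OO(\mu|\ln\mu|)$. The two incomplete returns and the difference
$\DD-D$ contribute $\OO(\sqrt{\mu|\ln\mu|})$.
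\end{proof}

\end{document}
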